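# Efficiency of First-Price Position Auctions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Many goods are sold by ranking bids and charging each winner her own bid. I study how much welfare this rule can lose when several positions or units are for sale and bidders have independent, asymmetric private values. I show that if the position weights are log-concave, every Bayes–Nash equilibrium attains at least a fraction $1-1/e^2\approx 0.865$ of the optimal welfare, and this constant is tight for the class. The class contains the pay-as-bid auction of any number of identical units to unit-demand bidders, and the generalized first-price auction with geometric click-through rates. The previous guarantee for these auctions was $1-1/e\approx 0.632$. The tight constant was known only for a single item.

## 1 Introduction

A seller with several things to sell often ranks the bids, serves the bidders in that order, and charges each what she offered. When bidders are asymmetric, they shade their bids by different amounts, so the ranking of bids can differ from the ranking of values.

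For example, the first sponsored search auctions gave the best slot to the highest bidder, the next slot to the next bidder, and so on, with each advertiser paying her own bid per click (Edelman, Ostrovsky and Schwarz, 2007). This is the generalized first-price auction. When the slots are identical, it is the pay-as-bid, or discriminatory, auction with unit demand.

How much welfare can such an auction lose? For one item, Jin and Lu (2023) showed that the worst-case ratio of equilibrium to optimal welfare, called the price of anarchy, is $1-1/e^2$. For several units or positions, the best general bound I know of is $1-1/e$. This leaves open whether selling several things at once makes the worst case worse.

Two difficulties separate this problem from the single-item one. First, an inefficient winner may bid far above the price at which the market clears, so first-order conditions at that price do not determine her value. Second, a bidder's incentives depend on all positions, while her contribution to optimal welfare depends only on the position she ought to get.

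I handle the first difficulty by summarizing the equilibrium in one aggregate function and inverting it. The result is the inverse bid function of a hypothetical outsider, which bounds the values of all winners at once. I handle the second by writing the loss as a difference of two terms. One is controlled by incentives, and the other does not depend on who the bidders are.

The main result is that, with log-concave position weights, the price of anarchy is exactly $1-1/e^2$. It allows any number of bidders and positions, arbitrary independent value distributions with finite means, mixed strategies, overbidding, and any rule for ordering tied bids. It settles the question for unit-demand pay-as-bid auctions and for log-concave position auctions. I do not settle it for weights that are not log-concave.

Section 2 reviews earlier work, and Section 3 sets up the model. Section 4 explains the argument through examples and states the theorem. Section 5 gives applications, and Section 6 discusses what remains open. Appendix A contains the proofs.

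## 2 Related Literature

**Single-item auctions.** Inefficiency under asymmetry goes back to Vickrey (1961). Syrgkanis and Tardos (2013) proved a welfare guarantee of $1-1/e$, Hoy, Taggart and Wang (2018) raised it to $0.743$, and Jin and Lu (2023) found the tight constant.

The closest work is Chen, Jin, Lu and Tang (2026), who give a short proof of the single-item lower bound. I use three ideas from the last two papers: the inverse bid function associated with the highest-bid distribution, conditioning values on bids being low, and the potential function $\Phi$ of Chen et al. Their argument relies on the structure of single-item equilibria, including a monotonicity property that fails with two units.

**Multi-unit and position auctions.** The position model is due to Edelman, Ostrovsky and Schwarz (2007) and Varian (2007). Chawla and Hartline (2013) show efficiency with symmetric bidders. With asymmetric bidders, de Keijzer, Markakis, Schäfer and Telelis (2013) obtain $1-1/e$ for the discriminatory auction, allowing submodular multi-unit demand. Hartline, Hoy and Taggart (2014) obtain the same constant for the generalized first-price auction.

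**Large markets.** Swinkels (2001) shows that large discriminatory auctions are asymptotically efficient under conditions on the environment. Hartline, Shah and vonAllmen (2026) study the price of anarchy with large supply under a lower bound on value densities. The bound here holds at every market size and needs no densities.

**Methods.** The convex envelopes below are a form of ironing, as in Myerson (1981). The ratio comparisons use a standard total positivity argument (Karlin, 1968).

## 3 Model

### 3.1 Setup

There are $n\ge2$ bidders and positions with weights $\alpha_1\ge\dots\ge\alpha_n\ge0$, where $\alpha_1>0$. I set $\alpha_m=0$ for $m>n$ and write $w_k=\alpha_k-\alpha_{k+1}$.

Bidder $i$ observes her value $v_i\ge0$ and submits a bid $b_i\ge0$, possibly using private randomization. Positions are assigned in decreasing order of bids. Ties are ordered by an arbitrary, possibly random, rule that depends on the bids. In position $m$, bidder $i$ earns $\alpha_m(v_i-b_i)$.

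Let $X_i(b)$ be her expected weight when she bids $b$. A pair $(v,c)$ is *optimal* for $i$ if $c$ maximizes $(v-b)X_i(b)$ over $b\ge0$. The strategies form a *Bayes–Nash equilibrium* if every $(v_i,b_i)$ is optimal almost surely.

Let $V_1\ge\dots\ge V_n$ be the ordered values and $m(i)$ the position of bidder $i$. Optimal and equilibrium welfare are
$$
\mathrm{OPT}=\sum_r\alpha_r\,\mathbb E V_r,\qquad W=\mathbb E\sum_i\alpha_{m(i)}v_i .
$$
The price of anarchy of a class of auctions is the infimum of $W/\mathrm{OPT}$ over its instances with $\mathrm{OPT}>0$ and their equilibria.

### 3.2 Examples of Position Weights

The weights $(1,0,\dots,0)$ give the first-price auction, and $k$ ones followed by zeros give the pay-as-bid auction of $k$ units. In sponsored search, $\alpha_m$ is the click-through rate of slot $m$. If the number of units $Q$ is drawn independently after bidding, then $\alpha_m=\Pr(Q\ge m)$.

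Conversely, every position auction is a sum of $k$-unit auctions with weights $w_k$, in which each bidder uses one bid for all $k$.

### 3.3 Regularity Assumptions

**Assumption 1.** *The values are independent and have finite means.*

Independence matters. With correlated values, $1-1/e$ is tight already for one item (Syrgkanis, 2014).

**Assumption 2.** *The weights are log-concave: $\alpha_{m+1}^2\ge\alpha_m\alpha_{m+2}$ for all $m$.*

This says that the fraction of weight retained when moving down one position does not increase down the list.

**Proposition 1 (Common weights are log-concave).** *Assumption 2 holds for*

1. *any number of identical units;*
2. *any auction with at most two positive weights;*
3. *weights that decline geometrically, linearly or concavely up to some position and are zero afterwards;*
4. *random supply $Q$ with a nondecreasing hazard rate.*

## 4 Efficiency Bound

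Fix an equilibrium. Let $B_i(b)=\Pr(b_i\le b)$. Let $N(b)$ count the bids strictly above $b$, and let $N_{-i}(b)$ count those not made by $i$. Define
$$
x_i(b)=\mathbb E\,\alpha_{1+N_{-i}(b)},\qquad G(b)=\mathbb E\,\alpha_{1+N(b)} .
$$
Thus $x_i$ is bidder $i$'s expected weight if she wins all ties. The aggregate $G$ is the same quantity for an *outsider* who bids against all $n$ bidders. Three informal examples show how it is used.

### 4.1 Example: One Position

With one item, $G=\prod_iB_i$. Suppose the equilibrium is smooth. A bidder who bids $b$ has value $b+x_i/x_i'$, which is at least the outsider's inverse bid $\varphi=b+G/G'$. A loser with value $v$ therefore accounts for a loss of at most $(v-\varphi(b))^+$ when the winning bid is $b$.

Her incentives also limit the density of rival bids at $b$. Chen et al. (2026) combine these facts to bound the loss by the expectation of
$$
\int G(b)\,\frac{(V_1-\varphi(b))^+}{V_1-b}\,db ,
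$$
and they show that this integral is at most $V_1/e^2$.

### 4.2 Example: Two Units

With several units, I need to bound the values of all winners, including those who bid above the clearing price. A nondecreasing inverse bid function would do this, but $b+G/G'$ need not be nondecreasing.

Take two units and three bidders, each with value $0$ or $1$ with equal probability. In equilibrium, type $0$ bids zero and type $1$ mixes on $(0,1/4]$, so that the bid distribution $B$ solves $(1-b)B(2-B)=3/4$. Then $G=3B^2-2B^3$ and
$$
b+\frac{G}{G'}=1-\frac{3-B}{4B(2-B)^2}.
$$
This equals $13/25$ at $B=3/4$ and tends to $1/2$ as $B\to1$.

I therefore use the outsider's global best response. Let $\underline b=\inf\{b\ge0:G(b)>0\}$, and let $L$ be the greatest convex minorant of $1/G$ on $(\underline b,\infty)$. For $b>\underline b$, define
$$
\widehat G(b)=\frac1{L(b)},\qquad \varphi(b)=b+\frac{L(b)}{|L'_-(b)|}\in(b,\infty], \tag{1}
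$$
where $L'_-$ is the left derivative. The left tangent to $L$ at $b$ meets the horizontal axis at $\varphi(b)$, so $\varphi$ is nondecreasing by convexity.

**Proposition 2 (The outsider bids most aggressively).** *Under Assumptions 1 and 2, if $(v,c)$ is optimal for some bidder and $c>\underline b$, then $v\ge\varphi(c)$.*

### 4.3 Example: Unequal Positions

Take two bidders and weights $(1,\varepsilon)$. Applying the single-item estimate to each bidder gives a loss of at most $e^{-2}\mathbb E(V_1+V_2)$. The target is $e^{-2}\mathbb E(V_1+\varepsilon V_2)$. The estimate wrongly charges the lower-valued bidder for missing the top position.

To remove this charge, consider the $k$-unit component. Let $A$ be its set of winners and $b$ the lowest winning bid. Put $d_i=(v_i-\varphi(b))^+$, with ordered values $d_{(1)}\ge\dots\ge d_{(n)}$. By Proposition 2, the loss is at most
$$
\sum_{r\le k}d_{(r)}-\sum_{i\in A}d_i=\sum_{i\notin A}d_i-\sum_{r>k}d_{(r)} . \tag{2}
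$$
Once the components are added up, the first term on the right involves each bidder's whole allocation $x_i$, so her incentive constraints control it. The second term involves only order statistics. Subtracting it leaves the $r$-th highest value with a charge proportional to $\alpha_r$.

### 4.4 The Bound

**Theorem 1.** *Under Assumptions 1 and 2, every Bayes–Nash equilibrium satisfies*
$$
\mathrm{OPT}-W\ \le\ \frac1{e^2}\sum_{r=1}^n\alpha_r\,\mathbb E(V_r-\underline b)^+\ \le\ \frac{\mathrm{OPT}}{e^2}. \tag{3}
$$
*The price of anarchy of first-price position auctions with log-concave weights is exactly $1-1/e^2$.*

The new part is inequality (3), and its proof is self-contained. For tightness I use Theorem 1 of Jin and Lu (2023): over single-item first-price auctions with independent values, the infimum of $W/\mathrm{OPT}$ is $1-1/e^2$. Those auctions belong to the class.

## 5 Applications

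The first application follows from Proposition 1.

**Corollary 1 (Pay-as-bid auctions).** *With independent unit-demand bidders, every equilibrium of the pay-as-bid auction of $k$ units has $W\ge(1-1/e^2)\mathrm{OPT}$. No larger constant holds for all $k$. The same guarantee holds for random supply with a nondecreasing hazard rate.*

In sponsored search, bidder $i$ may have a known quality $q_i>0$ and receive $q_i\alpha_m$ clicks in position $m$. If bidders are ranked by $q_ib_i$, this is the model above with values $q_iv_i$ and bids $q_ib_i$.

**Corollary 2 (Quality scores).** *The guarantee $1-1/e^2$ holds for the quality-weighted generalized first-price auction with log-concave click-through rates.*

Finally, suppose the seller values each unit of weight at $\pi>0$ and accepts only bids of at least $\pi$. Bidders may abstain. Gains from trade are $\mathbb E\sum\alpha_{m(i)}(v_i-\pi)$, summed over participants. The term $\underline b$ in (3) gives the following.

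**Corollary 3 (Gains from trade).** *Under Assumptions 1 and 2, every equilibrium with this reserve attains at least a fraction $1-1/e^2$ of the first-best gains from trade $\sum_r\alpha_r\mathbb E(V_r-\pi)^+$.*

## 6 Discussion

Within the log-concave class, selling several positions together has the same worst case as selling one item. The theorem does not identify the worst case for each fixed weight vector, where the guarantee may be better. It also does not cover bidders who demand several units.

Log-concavity enters only through Proposition 2. For arbitrary weights, (3) therefore holds in any equilibrium that satisfies the conclusion of that proposition. The conclusion can fail, as the next example shows.

### 6.1 Example: Weights That Are Not Log-Concave

Take weights $(2,1,1)$. Bidders 1 and 2 have uniform values on $[0,1]$, and bidder 3 has value zero. It is an equilibrium for bidder 3 to bid zero and for the others to bid $s(v)=v^2/(2+2v)$, because imitating type $t$ yields $v(1+t)-t^2/2$.

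Here $G(s(t))=1+t^2$, and an outsider with value at most $\sqrt2-1$ optimally bids zero. Hence $\varphi\ge\sqrt2-1$, although bidders with arbitrarily small values make positive bids.

This equilibrium is efficient, so it does not contradict (3). Whether (3) holds for all decreasing weights, including power laws, remains open.

## A Proofs

### A.1 Proof of Proposition 1

The inequality is automatic when $\alpha_{m+2}=0$, which covers case 2. Otherwise it is an equality for identical units and geometric weights. For linear or concave weights, $\alpha_{m+1}\ge(\alpha_m+\alpha_{m+2})/2\ge\sqrt{\alpha_m\alpha_{m+2}}$. For random supply, $\alpha_{m+1}/\alpha_m=1-\Pr(Q=m\mid Q\ge m)$ is nonincreasing. ∎

### A.2 Proof of Proposition 2

The functions $x_i$ and $G$ are nondecreasing and right-continuous, and they tend to $\alpha_1$. Write $x_i^-(b)=\mathbb E\,\alpha_{2+N_{-i}(b)}$. By independence,
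$$
G=B_ix_i+(1-B_i)x_i^-,\qquad\text{so}\qquad B_ix_i\le G\le x_i. \tag{4}
$$
For any tie-breaking rule, $X_i(b)\le x_i(b)\le X_i(b')$ whenever $b<b'$.

Let $\tau_k$ be the $k$-th highest bid, with distribution function $G_k(b)=\Pr(N(b)<k)$. Then $G=\sum_kw_kG_k$. Define
$$
K_r(b)=\sum_{k<r}w_kG_k(b)=\mathbb E(\alpha_{1+N(b)}-\alpha_r)^+ .
$$

**Lemma 1 (Optimal bids).** *Let $(v,c)$ be optimal for $i$, with payoff $u$.*

*(a) $u\ge(v-b)x_i(b)$ for all $b\ge0$.*

*(b) If $v>c$, then $X_i(c)=x_i(c)$. If $X_i(c)>0$, then $v\ge c$.*

*(c) If $v>\underline b$ or $c>\underline b$, then $v>c$ and $u=(v-c)x_i(c)>0$.*

*(d) If $c>\underline b$ and $(v',c')$ is optimal for $i$ with $c'<c$, then $v'\le v$.*

*(e) Almost surely, $v_i>\underline b$ implies $b_i\ge\underline b$.*

*Proof.* Bidding zero shows that $u\ge0$, which gives (a) for $b\ge v$. For $b<v$, take bids decreasing to $b$. Part (b) follows from (a) at $b=c$ and from $u\ge0$.

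For (c), suppose first that $c>\underline b$. Then $X_i(c)>0$ by (4), so $v\ge c>\underline b$. Now if $v>\underline b$, applying (a) at some $b\in(\underline b,v)$ gives $u>0$. Hence $v>c$, and (b) applies.

For (d), we have $X_i(c')<X_i(c)$, since otherwise type $v$ would strictly prefer $c'$. Adding the two optimality conditions gives $(v-v')(X_i(c)-X_i(c'))\ge0$.

For (e), almost surely $B_i(b)>0$ for every $b>b_i$. If $v_i>\underline b$, then $x_i(b_i)>0$ by (c). So (4) gives $G(b)>0$ for every $b>b_i$. ∎

**Lemma 2 (Monotone ratios).** *On $(\underline b,\infty)$, each $K_r/G$ is nondecreasing. Under Assumption 2, so is each $G/x_i$.*

*Proof.* Let $f,h$ be nonnegative sequences indexed by $m\ge0$, with $h$ nonincreasing and $f_mh_l\ge f_lh_m$ for $m<l$. Let $S$ be a sum of independent Bernoulli variables. Its probabilities $s_m$ are log-concave without internal zeros, so $s_ms_{l-1}\ge s_{m-1}s_l$ for $m<l$. Hence
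$$
\mathbb Ef_S\,\mathbb Eh_{S+1}-\mathbb Ef_{S+1}\,\mathbb Eh_S
=\sum_{m<l}(f_mh_l-f_lh_m)(s_ms_{l-1}-s_{m-1}s_l)\ge0 .
$$
If $Z$ is a further independent Bernoulli variable, it follows that $\mathbb Ef_{S+Z}/\mathbb Eh_{S+Z}$ weakly increases when $\Pr(Z=1)$ falls. A positive denominator stays positive.

Raising $b$ lowers each probability $1-B_j(b)$. Changing these one at a time shows that $\mathbb Ef_{N(b)}/\mathbb Eh_{N(b)}$ is nondecreasing in $b$. The same holds with $N_{-i}$.

Take $h_m=\alpha_{m+1}$. The choice $f_m=(\alpha_{m+1}-\alpha_r)^+$ gives the first claim. Under Assumption 2, $f_m=\alpha_{m+2}$ is also admissible, so $x_i^-/x_i$ is nondecreasing. By (4),
$$
G/x_i=1-(1-B_i)(1-x_i^-/x_i),
$$
and both factors in the product are nonnegative and nonincreasing. ∎

*Proof of the proposition.* By Lemma 1, $v>c$ and $(v-c)x_i(c)\ge(v-b)x_i(b)$. For $b\in(\underline b,c]$, Lemma 2 turns this into $(v-c)G(c)\ge(v-b)G(b)$. Since $L(c)\le1/G(c)$, the line
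$$
\lambda(b)=L(c)\,\frac{v-b}{v-c}
$$
lies below $1/G$ on $(\underline b,c]$.

Suppose $v<\varphi(c)$. Then the slope of $\lambda$ is strictly less than $L'_-(c)$, so $\lambda\le L\le 1/G$ on $[c,\infty)$. Thus $\lambda$ is a convex minorant of $1/G$, and $\lambda\le L$ everywhere. Equality at $c$ forces its slope to be at least $L'_-(c)$, a contradiction. ∎

### A.3 Proof of Theorem 1

I first split the loss as in (2) and bound the losers' term by incentives. I then express both terms through the inverse of $\widehat G$ and apply a potential function to each rank.

For $b>\underline b$, let $\tilde v^{\,b}_1,\dots,\tilde v^{\,b}_n$ be independent, with $\tilde v_i^{\,b}$ distributed as $v_i$ conditional on $b_i<b$. If that event has probability zero, set $\tilde v_i^{\,b}=0$. Let $\widetilde V_r^{\,b}$ be the $r$-th highest of these variables. Lemma 1(d) gives the stochastic ordering
$$
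\widetilde V_r^{\,b}\ \le_{\rm st}\ \widetilde V_r^{\,b'}\ \le_{\rm st}\ V_r\qquad(\underline b<b\le b'). \tag{5}
$$

**Lemma 3 (Splitting the loss).** *$\mathrm{OPT}-W\le S_1-S_2$, where*
$$
S_1=\sum_i\mathbb E\int_{(\underline b,\infty)}\mathbf 1\{b_i<b\}\,(v_i-\varphi(b))^+\,dx_i(b),
$$
$$
S_2=\sum_r\int_{(\underline b,\infty)}\mathbb E(\widetilde V_r^{\,b}-\varphi(b))^+\,dK_r(b).
$$

Both sums are finite by Assumption 1.

*Proof.* Let $A_k$ be the set of bidders in the first $k$ positions, and let $\Delta_k=\sum_{r\le k}V_r-\sum_{i\in A_k}v_i$. Then $\mathrm{OPT}-W=\sum_{k<n}w_k\mathbb E\Delta_k$. Fix $k<n$ with $w_k>0$, and call the members of $A_k$ winners. Since $w_kG_k\le G$, we have $\tau_k\ge\underline b$ almost surely.

*Ties.* Two facts hold almost surely. First, every winner has $v_i\ge b_i$, by Lemma 1(b) and $\alpha_k>0$. Second, a bidder with $v_i>b_i=\tau_k$ wins. Indeed, $X_i(b_i)=x_i(b_i)$ means that she almost surely receives the weight $\alpha_{1+N_{-i}(b_i)}$, which is at least $\alpha_k>\alpha_{k+1}$.

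If $\tau_k=\underline b$, these facts and Lemma 1(e) show that winners have values at least $\underline b$ and losers have values at most $\underline b$. So $\Delta_k=0$. If $\tau_k>\underline b$, Lemma 1(c) and the second fact show that the losers are exactly the bidders with $b_i<\tau_k$.

*Resampling.* On the latter event, condition on $A_k=A$ and on the winners' values and bids. This fixes $\tau_k=b$. The only restriction on the other bidders is that each bids below $b$, so their values are independent with the laws of $\tilde v_i^{\,b}$.

Put $\tilde v_i=v_i$ for losers. For each winner, draw $\tilde v_i$ independently from the law of $\tilde v_i^{\,b}$. By Lemma 1(d), $\tilde v_i\le v_i$. The vector $\tilde v$ has the law of $\tilde v^{\,b}$, whatever $A$ is.

Let $d_i=(v_i-\varphi(b))^+$ and $\tilde d_i=(\tilde v_i-\varphi(b))^+$. Every winner has $v_i\ge\varphi(b_i)\ge\varphi(b)$ by Proposition 2. Therefore
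$$
\Delta_k\le\sum_{r\le k}d_{(r)}-\sum_{i\in A}d_i
\le\sum_{r\le k}\tilde d_{(r)}-\sum_{i\in A}\tilde d_i
=\sum_{i\notin A}d_i-\sum_{r>k}\tilde d_{(r)} .
$$
The middle inequality holds because lowering one coordinate by some amount lowers the sum of the $k$ largest by at most that amount.

*Summing.* Take expectations, multiply by $w_k$ and sum over $k$. The last term gives $S_2$. For the other term, let $\tau_{k,-i}$ be the $k$-th highest bid among $i$'s rivals. The events $b_i<\tau_k$ and $b_i<\tau_{k,-i}$ coincide, and on them $\tau_k=\tau_{k,-i}$. This threshold is independent of $(v_i,b_i)$, and
$$
x_i(b)=\alpha_n+\sum_{k<n}w_k\Pr(\tau_{k,-i}\le b).
$$
So that term gives $S_1$. ∎

Define $\psi(v,b)=(v-\varphi(b))/(v-b)$ if $v>\varphi(b)$, and $\psi(v,b)=0$ otherwise. This function is nondecreasing in $v$.

**Lemma 4 (Upward deviations).**
$$
S_1\le\sum_r\int_{\underline b}^\infty\widehat G(b)\,\mathbb E\,\psi(\widetilde V_r^{\,b},b)\,db .
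$$

*Proof.* Fix $i$. Types $v\le\underline b$ contribute nothing to $S_1$. By Lemma 1(e), it suffices to consider an optimal pair $(v,c)$ with $v>\underline b$, $c\ge\underline b$ and $B_i>0$ on $(c,\infty)$. Its payoff is $u=(v-c)x_i(c)>0$.

*Ironing $x_i$.* Let $L_i$ be the greatest convex minorant of $1/x_i$ on $[c,\infty)$. It is nonincreasing and at least $1/\alpha_1$. By Lemma 1(a), the line $(v-b)/u$ lies below $1/x_i$ and touches it at $c$. Hence $L_i(c)=1/x_i(c)$, $L_i(b)\ge(v-b)/u$, and $L_i$ is Lipschitz with constant $1/u$.

So $y=1/L_i$ is locally absolutely continuous, with $y\ge x_i$, $y(c)=x_i(c)$, and
$$
y'(b)\le\frac{y(b)^2}{u}\le\frac{y(b)}{v-b}\qquad\text{for almost every }b\in(c,v). \tag{6}
$$
The same supporting-line argument, using Lemma 1(c), shows that $L_i(c')=1/x_i(c')$ whenever $c'>c$ is optimal for some value.

*Comparison with the outsider.* I claim that
$$
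B_i(b)\,y(b)\le\widehat G(b)\qquad(b>c). \tag{7}
$$
Fix $b>c$ and let $a=\min\{s\ge c:B_i(s)=B_i(b)\}$. If $a>c$, every interval $(a-\varepsilon,a]$ contains optimal bids of $i$. Continuity of $L_i$ and monotonicity of $x_i$ then give $L_i(a)\ge1/x_i(a)$. So $L_i(a)=1/x_i(a)$, whether $a>c$ or $a=c$.

For $s>a$, (4) gives
$$
B_i(b)L(s)\le\frac{B_i(s)}{G(s)}\le\frac1{x_i(s)}\le L_i(a).
$$
Consider the function equal to $L_i$ on $[c,a]$ and to $\max\{L_i,B_i(b)L\}$ on $(a,\infty)$. By the last display, it is continuous and lies below $1/x_i$. It is convex on each piece, and its right derivative at $a$ is at least that of $L_i$, so it is convex. It must therefore equal $L_i$. Thus $B_i(b)L(s)\le L_i(s)$ for $s>a$, and letting $s\downarrow b$ proves (7).

*Integration.* The function $(v-\varphi)^+$ is nonincreasing and vanishes on $[v,\infty)$. Its upper level sets in $(c,\infty)$ are intervals starting at $c$. The measure $dx_i$ gives such an interval no more mass than $dy$ does. With (6) and (7), this yields
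$$
\int_{(c,\infty)}(v-\varphi)^+\,dx_i\le\int_c^\infty(v-\varphi)^+\,y'\,db\le\int_c^\infty\frac{\widehat G(b)}{B_i(b)}\,\psi(v,b)\,db .
$$
Now average over $(v,c)$. Where $B_i(b)>0$,
$$
\frac{\mathbb E[\psi(v_i,b)\mathbf 1\{b_i<b\}]}{B_i(b)}\le\mathbb E\,\psi(\tilde v_i^{\,b},b).
$$
Summing over bidders is the same as summing over ranks, which proves the lemma. ∎

**Inverting the aggregate.** Let $g_0=G(\underline b)$. I use three properties of the envelope.

1. $L$ is convex and $1/\alpha_1\le L\le1/G$. So $\widehat G$ is continuous, tends to $\alpha_1$, and is strictly increasing while it is below $\alpha_1$. In the interior of the set where $\widehat G=\alpha_1$, we have $\varphi=\infty$.
2. $\widehat G(\underline b+)=g_0$. Indeed, for $0<M<1/g_0$ (with $1/0=\infty$) and small $\varepsilon$, the line through $(\underline b,M)$ and $(\underline b+\varepsilon,0)$ lies below $1/G$.
3. If $G(b)<\widehat G(b)$, then $L$ is affine near $b$. Indeed, $1/G$ is lower semicontinuous, so replacing $L$ by its chord on a small interval around $b$ leaves it a convex minorant.

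If $g_0=\alpha_1$, then $\varphi=\infty$ throughout and Lemma 3 gives zero loss. Otherwise, for $g\in(g_0,\alpha_1)$, define
$$
p(g)=\widehat G^{-1}(g),\qquad R(g)=\varphi(p(g)),\qquad \beta(g)=\min\{b:G(b)\ge g\}.
$$
Then $\underline b<p\le\beta$, and $R$ is finite and nondecreasing. The function $p$ is locally Lipschitz, and (1) gives
$$
p'(g)=\frac{R(g)-p(g)}{g}\qquad\text{almost everywhere.} \tag{8}
$$
On $[p(g),\beta(g))$ we have $G<g\le\widehat G$. By property 3, the left tangents to $L$ at $p(g)$ and $\beta(g)$ coincide, so
$$
\varphi(\beta(g))=R(g). \tag{9}
$$

Since $0\le dK_r\le dG$ as measures, I can define
$$
\rho_r(g)=1-\frac{dK_r}{dG}(\beta(g))\in[0,1],\qquad \ell(v,g)=(R(g)-p(g))\,\psi(v,p(g)).
$$
The function $\ell$ is nondecreasing in $v$, and $0\le\ell(v,g)\le(v-R(g))^+$.

**Lemma 5 (Loss by rank).**
$$
\mathrm{OPT}-W\le\sum_r\mathbb E\int_{g_0}^{\alpha_1}\rho_r(g)\,\ell(V_r,g)\,dg .
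$$

*Proof.* Substituting $b=p(g)$ in Lemma 4 and using (8) gives
$$
S_1\le\sum_r\int_{g_0}^{\alpha_1}\mathbb E\,\ell(\widetilde V_r^{\,p(g)},g)\,dg .
$$
The map $\beta$ carries Lebesgue measure on $(g_0,\alpha_1)$ to $dG$ on $(\underline b,\infty)$. By (9), (5) and the upper bound on $\ell$,
$$
S_2=\sum_r\int_{g_0}^{\alpha_1}(1-\rho_r)\,\mathbb E(\widetilde V_r^{\,\beta(g)}-R(g))^+\,dg
\ \ge\ \sum_r\int_{g_0}^{\alpha_1}(1-\rho_r)\,\mathbb E\,\ell(\widetilde V_r^{\,p(g)},g)\,dg .
$$
All these integrals are finite. Subtract, apply Lemma 3, and use (5) to replace $\widetilde V_r^{\,p(g)}$ by $V_r$. ∎

**Lemma 6 (The charge to one rank).** *For every $r$ and every $v\ge0$,*
$$
\int_{g_0}^{\alpha_1}\rho_r(g)\,\ell(v,g)\,dg\le e^{-2}\alpha_r(v-\underline b)^+ .
$$

*Proof.* Let $Y(g)=\alpha_r-\int_g^{\alpha_1}\rho_r$. We have $\beta(g)>b$ exactly when $g>G(b)$, and $G-K_r$ tends to $\alpha_r$. Hence
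$$
Y(G(b))=G(b)-K_r(b)\qquad(b>\underline b).
$$
By Lemma 2, $Y(g)/g$ is nonincreasing on $\{G(b):b>\underline b\}$. On an interval skipped by a jump of $G$, the function $Y$ is affine, so $Y(g)/g$ moves monotonically between its endpoint values. By continuity, $Y(g)/g$ is nonincreasing on all of $(g_0,\alpha_1)$. It follows that
$$
Y(g)\ge g\,\alpha_r/\alpha_1,\qquad g\rho_r(g)\le Y(g)\quad\text{almost everywhere.}
$$
If $\alpha_r=0$, then $\rho_r=0$ almost everywhere and the lemma holds. Otherwise $z=Y/\alpha_r$ takes values in $(0,1]$ and satisfies
$$
z'=\rho_r/\alpha_r,\qquad 0\le z'/z\le1/g. \tag{10}
$$

I use the potential of Chen et al. (2026):
$$
\Phi(z)=\begin{cases}e^{-2},&0<z\le e^{-2},\\[2pt] \dfrac{z\ln(1/z)}{4-\ln(1/z)},&e^{-2}\le z\le1.\end{cases}
$$
For $z\ge e^{-2}$, put $t=\ln(1/z)$ and $s=(2-t)/(4-t)$. Then $\Phi(z)/z=1-2s$ and $\Phi'(z)=-s^2$. So $\Phi$ is continuously differentiable and $0\le\Phi\le e^{-2}$. Moreover, for every $\sigma\ge0$,
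$$
\sigma\,\Phi(z)/z-\Phi'(z)\ge\sigma(1-\sigma). \tag{11}
$$
For $z\ge e^{-2}$, the difference between the two sides is $(\sigma-s)^2$. For $z\le e^{-2}$, the left side is at least $\sigma$.

The integrand in the lemma vanishes outside the interval $I=\{g:R(g)<v\}$. On $I$, put $m=v-p$ and $\sigma=(R-p)/m\in(0,1)$. Then $\ell=m\sigma(1-\sigma)$, and $m'=-\sigma m/g$ by (8). By (10) and (11), almost everywhere on $I$,
$$
-\frac{d}{dg}\big[m\,\Phi(z)\big]
=m\Big[\frac{\sigma\Phi(z)}{g}-\Phi'(z)z'\Big]
\ge mz'\Big[\frac{\sigma\Phi(z)}{z}-\Phi'(z)\Big]
\ge\frac{\rho_r\,\ell}{\alpha_r}.
$$
The function $m\Phi(z)$ is locally absolutely continuous and lies between $0$ and $e^{-2}(v-\underline b)^+$. Integrating over $I$ proves the lemma. ∎

Lemmas 5 and 6 give (3). The single-item theorem of Jin and Lu (2023) gives tightness. This proves Theorem 1. ∎

### A.4 Proof of Corollary 3

Add $n+1$ bidders who have value $\pi$, bid $\pi$, and lose ties to the original bidders. Extend the weights by zeros, remove the reserve, and represent abstention by a zero bid.

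Any bid below $\pi$ now receives weight zero, including a deviation by an added bidder. The added bidders cannot gain by bidding more, and the original bidders face the same choices as before. The new profile is therefore an equilibrium, with $\underline b\ge\pi$.

Its optimal welfare exceeds the original first-best gains from trade by $\pi\sum_r\alpha_r$. Its equilibrium welfare exceeds the original equilibrium gains from trade by the same amount. By (3), the loss is at most $e^{-2}\sum_r\alpha_r\mathbb E(V_r-\pi)^+$. ∎
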